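\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{rmk}[Th]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\W}{\mathcal W}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ud}{\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}

\title[Powers of determinants at large temperature]{Universality and Poisson statistics for powers of determinants at large temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study systems of $N$ particles on an arbitrary space whose joint density is proportional to $|\det(f_i(x_j))|^\beta$, where the $f_i$'s are orthonormal functions. For $0<\beta\le2$, we prove that if the associated projection kernels are bounded and have a local limit, then the local statistics near most points converge in total variation, to a point process which depends only on $\beta$ and on the limiting kernel. Universality of the kernel thus implies universality on the whole range $0<\beta\le 2$, in any dimension and without amenability. For the eigenfunctions of the Laplacian on a closed manifold, this gives a universal analogue of the Sine$_\beta$ process in every dimension. For the usual Euclidean limiting kernels, we also prove that the statistics are Poisson when $\beta\to0$, at any speed.
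\end{abstract}

\maketitle

\section{Introduction}

The density of a $\beta$-ensemble is the $\beta$-th power of the modulus of a determinant, and this definition makes sense on any space. Given orthonormal functions $f_1,\ldots,f_N$ on a measure space $(E,\mu)$, one considers the distribution
\begin{equation}\label{model}
\frac1Z\,\big|\det(f_i(x_j))_{i,j\le N}\big|^\beta\,\mu(\ud x_1)\cdots\mu(\ud x_N).
\end{equation}
Trigonometric polynomials give the circular $\beta$-ensemble. Holomorphic sections of a line bundle give the Coulomb gas on the sphere and, in higher dimension, the temperature-deformed processes of Berman \cite{Be2,Be3}. Eigenfunctions of a Laplacian give the powers of the ground state of a free Fermi gas. For $\beta=2$, the process is determinantal with kernel $K(x,y)=\sum_if_i(x)\overline{f_i(y)}$, and its local statistics are read off from the scaling limit of $K$. This limit is known in many settings, see e.g. \cite{BSZ,Be1,KaS}. For $\beta\ne2$, no such formula is available.

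On the line and on the circle, other tools take over. The matrix models of Dumitriu and Edelman \cite{DE} and their unitary analogues led to the Sine$_\beta$ process \cite{VV,KiS,Na}, whose universality was proved by Bourgade, Erd\H{o}s and Yau \cite{BEY}. In the plane, Lebl\'e and Serfaty \cite{LS} showed that the local limits of the Coulomb gas minimize a free energy, and Boursier and Lebl\'e \cite{BL} recently proved that the minimizer is unique at sufficiently high temperature. These works use the fact that the determinant factors into pair interactions. This fails for the Fermi gas in dimension at least two, and in complex dimension at least two. In the latter case the macroscopic behavior is understood \cite{Be2,Be3}, but we know of no result on the existence of a microscopic limit for a fixed $\beta\neq 2$ in either case.

As $\beta\to0$, one expects Poisson statistics. This was proved on the circle in \cite{KiS}, and for the Gaussian ensemble with $N\beta$ bounded by Benaych-Georges and P\'ech\'e \cite{BGP}, who left open the case $N\beta\to\infty$. The bounded regime was extended to general potentials and pair interactions in \cite{NT,La}. Parts of the intermediate regime are treated in \cite{PPT} for the planar Coulomb gas, and in \cite{DLP} at mesoscopic scales on the line.

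The aim of this article is to show that, at temperatures above the determinantal one, the scaling limit of $K$ is the only input needed. We prove that local convergence of the kernels implies local convergence of \eqref{model} for every $0<\beta\le2$ (Theorem \ref{main}). Each limiting kernel thereby generates a family of point processes indexed by $\beta$, of which $(\mathrm{Sine}_\beta)_{\beta\le 2}$ is one example. For the usual Euclidean kernels, this family joins the determinantal process to the Poisson process (Theorem \ref{poisson}).

The proof replaces \eqref{model} by a gas with a variable number of particles and bounded birth rates. For $\beta\le2$, the birth and death dynamics of this gas relaxes in a time which does not depend on the volume. Over a bounded time, the dynamics only depends on the kernel locally. The fast relaxation comes from log-concavity: on a finite set, Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV} proved that \eqref{model} is strongly log-concave for $\beta\le2$ (see also \cite{BH}). The entropy inequalities of the Appendix are continuum versions of known consequences of this property, and we give the references there. For $\beta=2$, local approximation without amenability goes back to Lyons and Thom \cite{LT}.

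\medskip
\noindent{\bf Notation.} A configuration is a collection of points, counted with multiplicity. We write $|X|$ for its size, $X\pm x$ for the addition or removal of a point, and $X(f)=\sum_{x\in X}f(x)$. On finite configurations, $\ud X$ is the measure which equals $\mu^{\otimes k}/k!$ on those of size $k$. We set $D_xF(X)=F(X+x)-F(X)$ and
$$\W(Q,Q')=\sup\{\E_QF-\E_{Q'}F\,;\ F\text{ bounded},\ |D_xF|\le1\text{ for all }x\}.$$
Note that $\W(Q,Q')\le\E|X\triangle X'|$ for any coupling of $Q$ and $Q'$. Relative entropy is denoted by $H(\cdot\,|\,\cdot)$. All spaces are standard Borel.

\section{Statement of results}

\subsection{Presentation of the model}
A \emph{projection kernel} on $(E,\mu)$ is a Hermitian kernel $K$ of an orthogonal projection of $L^2(\mu)$ such that, with $k_x=K(\cdot,x)$, we have $K(x,y)=\langle k_y,k_x\rangle$ for all $x,y$. Its range $V$ is the closed span of the $k_x$'s, and $f(x)=\langle f,k_x\rangle$ for $f\in V$. Throughout, all kernels satisfy
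$$K(x,x)\le M\qquad\text{for all }x,$$
for a fixed $M\ge1$. A \emph{change of gauge} replaces $K(x,y)$ by $g(x)K(x,y)\overline{g(y)}$, with $|g|=1$.

Suppose that $v=\mu(E)$ is finite. Then $N=\dim V\le Mv$. We put $\theta=\beta/2$ and $K_X=(K(x,y))_{x,y\in X}$. The law \eqref{model}, seen as a law on configurations, is
$$P(\ud X)=\frac{1}{Z_N}\,1_{|X|=N}(\det K_X)^\theta\,\ud X,\qquad Z_k=\int_{|X|=k}(\det K_X)^\theta\,\ud X.$$

\subsection{Local convergence of kernels}
Let $K_n$ be projection kernels on spaces $(E_n,\mu_n)$ of finite volume $v_n$. Let $K$ be a projection kernel on a space $(\X,m)$, which is the union of sets $W_1\subset W_2\subset\cdots$ of finite positive measure.

\begin{Def}\label{conv}
We say that $K_n$ \emph{converges locally} to $K$ if there are random maps $\varphi_n:\X\to E_n$ and $g_n:\X\to\{z\in\C\,;|z|=1\}$, defined on a common probability space, such that for every $j$:
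\begin{itemize}
\item[a)] for each $u\in\X$, the point $\varphi_n(u)$ has law $\mu_n/v_n$;
\item[b)] with probability tending to one, $\varphi_n$ is injective on $W_j$ and pulls $\mu_n$ back to a measure $J_nm$, and $\sup_{W_j}|J_n-1|\to0$ in probability;
\item[c)] with $\widehat K_n(u,u')=g_n(u)K_n(\varphi_nu,\varphi_nu')\overline{g_n(u')}$, we have, in probability,
$$\int_{W_j}|\widehat K_n(u,u)-K(u,u)|\,m(\ud u)+\iint_{W_j^2}|\widehat K_n-K|^2\,\ud m^{\otimes2}\longrightarrow0.$$
\end{itemize}
\end{Def}

Thus $\varphi_n$ is a microscopic chart around a uniformly chosen point. The kernel $K$ may be random, on the same probability space. This allows the limit to vary with the macroscopic position of the point.

Given $\varphi_n$ and a law $Q$ on configurations of $E_n$, we write $Q^{\varphi_n}$ for the law of $\varphi_n^{-1}(X)$ when $X\sim Q$. We denote by $d_j$ the total variation distance between the restrictions to $W_j$ of two point processes. By convention, a distance $d_j$ involving $\varphi_n$ equals $1$ if $\varphi_n$ is not injective on $W_j$.

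\subsection{Local regime for fixed $\beta\le2$}
Let $P_{n,\beta}$ be the law $P$ attached to $K_n$.

\begin{Th}[Universality]\label{main}
Let $0<\beta\le2$ and suppose that $K_n$ converges locally to $K$. There is a law $\mathcal P_{K,\beta}$ of a point process on $\X$ such that, for every $j$,
$$\E\,d_j\big(P_{n,\beta}^{\varphi_n},\mathcal P_{K,\beta}\big)\underset{n\to\infty}{\longrightarrow}0.$$
This law is a function of $K$ and $\beta$, and is the same for all sequences which converge locally to $K$.
\end{Th}

The expectation is over the chart, and is taken outside the distance. So the convergence holds near all base points but a vanishing fraction, without averaging over the base point.

\subsection{Case where $\beta\to0$}

\begin{Th}[Poisson limit]\label{poisson}
Let $\X=\R^d$, with Lebesgue measure and the balls $W_j$ of radius $j$ centered at $0$. Suppose that $K_n$ converges locally to a deterministic kernel $K$ such that
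\begin{itemize}
\item[a)] $K$ is translation invariant up to gauge, and $\rho=K(0,0)>0$;
\item[b)] each nonzero function of $V$ is nonzero almost everywhere.
\end{itemize}
Let $\pi$ be the law of the Poisson process with intensity $\rho$. Then for any positive sequence $\beta_n\to0$ and every $j$, we have $\E\,d_j(P_{n,\beta_n}^{\varphi_n},\pi)\to0$. Moreover, $d_j(\mathcal P_{K,\beta},\pi)\to0$ as $\beta\to0$.
\end{Th}

No relation between $\beta_n$ and the number of particles is required.

\subsection{Examples}
\emph{The Fermi gas.} Let $\mathcal M$ be a closed Riemannian manifold of dimension $d$ and let $L_n\to\infty$. Take $\mu_n=L_n^d\,\mathrm{vol}$, and let $V_n$ be spanned by the eigenfunctions of $-\Delta$ with eigenvalue at most $L_n^2$. Choose an orthonormal frame $e:\R^d\to T_x\mathcal M$ uniformly in the frame bundle and set $\varphi_n(u)=\exp_x(e(u)/L_n)$. Condition a) of Definition \ref{conv} holds because the geodesic flow preserves the Liouville measure, and b) is clear. H\"ormander's local Weyl law \cite[Th. 4.4]{Ho} (see also \cite{KaS}) states that $K_n(\varphi_nu,\varphi_nu')$ converges to
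$$K(u,u')=(2\pi)^{-d}\int_{|\xi|\le1}e^{i\xi\cdot(u-u')}\,\ud\xi,$$
uniformly in the frame and locally uniformly in $u,u'$. The functions of $V$ are analytic, so both theorems apply. We obtain, for each $d$ and each $0<\beta\le2$, one point process on $\R^d$ which is the local limit on every $d$-dimensional manifold. For $d=1$, the model is the circular ensemble and the limit is Sine$_\beta$, up to scaling \cite{KiS,Na}.

\emph{Complex manifolds.} Let $\mathcal L$ be a positive Hermitian line bundle on a compact complex manifold of dimension $d$, endowed with the K\"ahler metric given by the curvature. Let $V_n$ be the space of holomorphic sections of $\mathcal L^n$, seen as functions through a measurable unit section. Use the same charts, with unitary frames and at scale $n^{-1/2}$. By \cite[Th. 3.1]{BSZ}, the suitably normalized kernels converge locally uniformly, up to gauge, to
$$K(u,u')=\pi^{-d}\exp\big(u\cdot\bar u'-|u|^2/2-|u'|^2/2\big).$$
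Both theorems apply. The Riemann sphere gives the two-dimensional Coulomb gas. As its law is rotation invariant, the convergence then holds at every point.

\emph{Hyperbolic surfaces.} Let $(E_n)$ be a tower of finite normal covers of a closed hyperbolic surface, whose fundamental groups have trivial intersection. Let $V_n$ be the space of holomorphic $q$-differentials, for a fixed $q\ge2$. Let $\varphi_n$ be the covering map from the hyperbolic plane which sends a fixed unit vector to a uniform one. The kernel $K_n$ is the Poincar\'e series of the corresponding kernel $K$ of the plane, and $|K|=\frac{2q-1}{4\pi}\cosh^{-2q}(\mathrm{dist}/2)$. This series converges absolutely and the injectivity radius tends to infinity, so $K_n$ converges locally to $K$. Theorem \ref{main} applies, although the boundary of a large ball is not negligible here.

\begin{rmk}
We prove nothing for $\beta>2$, where the positivity of Lemma \ref{positive} fails, and we give no rate of convergence. We also assume that the volumes are finite, so ensembles on the whole line with a confining potential are not covered as they stand.
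\end{rmk}

\subsection{A local sampling procedure}
Theorem \ref{main} rests on the following procedure, which makes sense for a kernel $K$ on a $\sigma$-finite space $(E,\mu)$. Its parameters are $\pp=(s,T,h,\delta,D,p)$, where $s,D\ge1$, $T>0$, $T/h$ is a positive integer, $0<\delta\le1$, and $p(t)=\sum_lp_lt^l$ is a real polynomial. Set $\Lambda=2sM$ and
$$K^\delta=K\,(1-\delta/|K|)_+,\qquad k_x^\delta=K^\delta(\cdot,x),\qquad\Gamma(x,y)=\langle k_y^\delta,k_x^\delta\rangle.$$
As $|K^\delta|\le\min(|K|,|K|^2/\delta)$, we have
\begin{equation}\label{rows}
|\Gamma|\le M,\qquad\|k_x^\delta\|_{L^1}\le M/\delta,\qquad\int|\Gamma(x,y)|\,\mu(\ud y)\le M^2/\delta^2.
\end{equation}
For a configuration $Y$ and $y\in Y$, let $\chi_y=\min\big(1,D/\sum_{y'\in Y}|\Gamma(y,y')|\big)$. Define
\begin{equation}\label{atilde}
\tilde a(x|Y)=p_0\Gamma(x,x)+\sum_{l\ge1}p_l\sum_{y_1,\ldots,y_l\in Y}\Gamma(x,y_1)\chi_{y_1}\Gamma(y_1,y_2)\chi_{y_2}\cdots\chi_{y_l}\Gamma(y_l,x),
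\end{equation}
and $\tilde\lambda(x|Y)=(s^{-1}+s[\tilde a(x|Y)])^\theta$, where $[a]$ is the point of $[0,M]$ closest to $a$. The sums converge absolutely as soon as $\sum_{y\in Y}|\Gamma(x,y)|<\infty$.

Let $\Pi$ be a Poisson process of \emph{proposals} $(x,t,r,\ell)\in E\times(0,T]\times[0,\Lambda]\times\R_+$, with intensity $\mu(\ud x)\,\ud t\,\ud r\,e^{-\ell}\ud\ell$. We often identify a proposal with its position $x$. Let $Y_t$ be the configuration of accepted proposals which are alive at time $t$, where a proposal is alive during $[t,t+\ell)$. Starting from $Y_0=\emptyset$, a proposal with $ih<t\le(i+1)h$ is accepted if $r\le\tilde\lambda(x|Y_{ih})$. By \eqref{rows}, this is almost surely well defined. We denote by $Q^\pp_K$ the law of $Y_T$. It does not depend on the gauge.

\begin{propo}[Global approximation]\label{approx}
Suppose that $v<\infty$ and $0<\theta\le1$. Set
$$\tau(\delta)=\frac1v\int\|k_x-k_x^\delta\|^2\mu(\ud x),\qquad\varepsilon=\sup_{0\le t\le D}\Big|p(t)-\frac1{1+s^2t}\Big|.$$
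If $2M^2s^{-\theta}$, $\Lambda e^{-T}$ and $\varepsilon$ are at most $1$, then
$$\frac1v\W(P,Q_K^\pp)\le30M^3s^{-\theta/2}+20M^2\sqrt{\Lambda e^{-T}}+C\Big(h+\sqrt{\tau(\delta)}+\frac1{\delta^2D}+\varepsilon\Big),$$
where $C$ depends only on $M,s,T$.
\end{propo}

\section{Proof of Proposition \ref{approx}}

\subsection{Partition functions}
We introduce the regularized gas
$$\nu(\ud X)=\frac1\Xi\,w(X)\,\ud X,\qquad w(X)=\det(s^{-1}I+sK_X)^\theta,\qquad\Xi=\int w(X)\,\ud X,$$
in which the number of particles is free.

\begin{lem}\label{partition}
For all $s\ge1$ and $0<\theta\le1$, we have
\begin{equation}\label{xi}
s^{\theta N}Z_N\le\Xi\le s^{\theta N}Z_N\exp(2M^2s^{-\theta}v).
\end{equation}
Moreover, $H(P|\nu)\le2M^2s^{-\theta}v$ and $\log\E_\nu e^{|X|}\le5M^2v$.
\end{lem}

\begin{proof}
Let $|X|=k<N$ and $\det K_X>0$. Then $\det K_{X+x}=q(x)\det K_X$, where $q(x)$ is the squared distance from $k_x$ to the span of the $k_y$, $y\in X$. We have $\int q\,\ud\mu=N-k$ and $q\le M$, hence $q^\theta\ge q/M$. It follows that $(k+1)Z_{k+1}\ge(N-k)Z_k/M$, so that
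$$Z_k\le\binom NkM^{N-k}Z_N.$$
Expanding the determinant and using $\theta\le1$, we get
$$w(X)\le\sum_{S\subset X}s^{\theta|S|}(\det K_S)^\theta\,s^{-\theta|X\setminus S|}.$$
Hence for $z\ge1$,
$$\int z^{|X|}w(X)\,\ud X\le e^{zs^{-\theta}v}\sum_{k\le N}(zs^\theta)^kZ_k\le e^{zs^{-\theta}v}(zs^\theta)^NZ_N(1+Ms^{-\theta})^N.$$
On the other hand, $w(X)\ge s^{\theta N}(\det K_X)^\theta$ when $|X|=N$. This gives the lower bound in \eqref{xi}, and also $\ud P/\ud\nu\le\Xi/(s^{\theta N}Z_N)$. We conclude by taking $z=1$ and $z=e$, and using $N\le Mv$.
\end{proof}

\subsection{Birth rates}
Let $G_X=\sum_{y\in X}\langle\cdot,k_y\rangle k_y$ and $R_X=(1+s^2G_X)^{-1}$, which are operators on $L^2(\mu)$. As $w(X)=(s^{-|X|}\det(1+s^2G_X))^\theta$, we have
$$\lambda(x|X):=\frac{w(X+x)}{w(X)}=\big(s^{-1}+s\,a(x|X)\big)^\theta,\qquad a(x|X)=\langle R_Xk_x,k_x\rangle\in[0,M].$$
In particular $\lambda\le\Lambda$, and $\lambda$ is an $s^2$-Lipschitz function of $a$. Since $\int\langle\cdot,k_x\rangle k_x\,\mu(\ud x)$ is the projection $K$, any self-adjoint operator $B$ satisfies
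\begin{equation}\label{trace}
\int|\langle Bk_x,k_x\rangle|\,\mu(\ud x)\le\Tr|KBK|.
\end{equation}
The operator $R_X-R_{X+y}$ has rank and norm at most one. Therefore
\begin{equation}\label{lip}
\int|\lambda(x|X+y)-\lambda(x|X)|\,\mu(\ud x)\le s^2.
\end{equation}

\begin{lem}\label{positive}
If $\theta\le1$, then for every $X$ the kernel
$$\Phi_X(x,y)=\lambda(x|X)\big(\lambda(y|X)-\lambda(y|X+x)\big)$$
is positive semidefinite.
\end{lem}

\begin{proof}
Let $b(x)=s^{-1}+s\,a(x|X)$ and $c(x,y)=s\langle R_Xk_y,k_x\rangle/\sqrt{b(x)b(y)}$. The kernel $c$ is positive semidefinite and $|c|<1$. Computing $w(X+x+y)/w(X)$ as the power of a $2\times2$ determinant, we find
$$\Phi_X(x,y)=\lambda(x|X)\lambda(y|X)\big(1-(1-|c(x,y)|^2)^\theta\big).$$
For $\theta\le1$, the power series of $1-(1-t)^\theta$ has nonnegative coefficients. Each kernel $|c|^{2l}$ is positive semidefinite by the Schur product theorem.
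\end{proof}

Let $(X_t)$ be the process, started from $\emptyset$, in which particles are born at rate $\lambda(x|X)\mu(\ud x)$ and die at rate one. Let $Q_T$ be the law of $X_T$. By Lemmas \ref{partition} and \ref{positive}, Proposition \ref{entropy} of the Appendix applies with $B=5M^2$. It gives
\begin{equation}\label{two}
\W(P,\nu)\le30M^3s^{-\theta/2}v,\qquad\W(Q_T,\nu)\le20M^2\sqrt{\Lambda e^{-T}}\,v.
\end{equation}
It remains to compare $Q_T$ and $Q_K^\pp$. From now on, $C$ denotes constants depending only on $M,s,T$.

\subsection{Localization of the rates}

\begin{lem}\label{local}
There is a random variable $\mathcal R$ such that $\int|\lambda(x|Y)-\tilde\lambda(x|Y)|\,\mu(\ud x)\le\mathcal R$ for all $Y\subset\Pi$, and
$$\E\,\mathcal R\le Cv\big(\sqrt{\tau(\delta)}+\delta^{-2}D^{-1}+\varepsilon\big).$$
\end{lem}

\begin{proof}
Let $A,A':\C^Y\to L^2(\mu)$ have columns $k_y$ and $k_y^\delta$, respectively, and put
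$$R'=(1+s^2A'A'^*)^{-1},\qquad\tilde G=\sum_{y\in Y}\chi_y\langle\cdot,k_y^\delta\rangle k_y^\delta,\qquad\tilde R=(1+s^2\tilde G)^{-1}.$$
Then $\tilde a(x|Y)=\langle p(\tilde G)k_x^\delta,k_x^\delta\rangle$. We pass from $a$ to $\tilde a$ in four steps, and bound each error in $L^1(\mu)$, using \eqref{trace} for the first three.

First, we have
$$R_Y-R'=s^2R_Y\big((A'-A)A'^*+A(A'-A)^*\big)R',$$
and both $sR_YA$ and $sA'^*R'$ have norm at most $1/2$. So $\|R_Y-R'\|_{\rm HS}\le s\|A-A'\|_{\rm HS}$. Replacing $R_Y$ by $R'$ thus costs at most
$$s\sqrt N\Big(\sum_{y\in\Pi}\|k_y-k_y^\delta\|^2\Big)^{1/2}.$$
The mean of this quantity is at most $s\sqrt{M\Lambda T\tau(\delta)}\,v$.

Second, $R'-\tilde R$ has norm at most one, and its rank is at most the number of $y\in Y$ with $\chi_y<1$. So replacing $R'$ by $\tilde R$ costs at most
$$\#\Big\{y\in\Pi\,;\ \sum_{y'\in\Pi}|\Gamma(y,y')|>D\Big\}.$$
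By the Mecke formula, Markov's inequality and \eqref{rows}, the mean of this number is at most $\Lambda Tv(M+\Lambda TM^2\delta^{-2})/D$.

Third, $\tilde G$ has the same nonzero eigenvalues as the matrix $(\chi_y\Gamma(y,y'))_{y,y'\in Y}$, whose absolute row sums are at most $D$. So $0\le\tilde G\le D$, and replacing $\tilde R$ by $p(\tilde G)$ costs at most $\varepsilon N$.

Last, $\|p(\tilde G)\|\le2$, so replacing $k_x$ by $k_x^\delta$ costs at most $4\sqrt{M\tau(\delta)}\,v$.

Projecting $\tilde a$ on $[0,M]$ can only reduce the error. We take for $\mathcal R$ the sum of the four bounds, multiplied by $s^2$.
\end{proof}

\subsection{Coupling}
As in \cite{GK}, we build $(X_t)$ from $\Pi$ by accepting a proposal $(x,t,r,\ell)$ when $r\le\lambda(x|X_{t-})$. Let $\Delta_t$ be the number of proposals made before time $t$ on which the two decisions differ, so that $|X_t\triangle Y_t|\le\Delta_t$. For $ih<t\le(i+1)h$, counting births and deaths gives $\E|Y_t\triangle Y_{ih}|\le2\Lambda hv$. By \eqref{lip} and Lemma \ref{local},
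$$\frac{\ud}{\ud t}\E\Delta_t=\E\int|\lambda(x|X_t)-\tilde\lambda(x|Y_{ih})|\,\mu(\ud x)\le s^2(\E\Delta_t+2\Lambda hv)+\E\,\mathcal R.$$
Gronwall's lemma yields
$$\W(Q_T,Q_K^\pp)\le\E\Delta_T\le Te^{s^2T}(2s^2\Lambda hv+\E\,\mathcal R).$$
Together with \eqref{two}, this proves the proposition.\qed

\section{Proof of Theorem \ref{main}}

\subsection{From global to local distances}

\begin{lem}\label{tv}
Let $Q,Q'$ be laws on configurations of $E_n$ which do not charge $\mu_n$-null sets of positions. Then
$$\E\,d_j(Q^{\varphi_n},Q'^{\varphi_n})\le\frac{2m(W_j)}{v_n}\W(Q,Q')+o(1),$$
where $o(1)$ tends to $0$ as $n\to\infty$ and does not depend on $Q,Q'$.
\end{lem}

\begin{proof}
Let $\Omega$ be the event that $\varphi_n$ is injective on $W_j$, with $J_n\le2$ there. Its probability tends to one. On $\Omega$, let $\mathcal A$ be a set of configurations of $W_j$ which achieves the total variation distance. It can be chosen measurably in $\varphi_n$, by taking jointly measurable versions of the densities. Put
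$$F(X)=\mathbb P\big(\Omega,\ \varphi_n^{-1}(X)\cap W_j\in\mathcal A\big).$$
Then $\E_QF-\E_{Q'}F=\E[1_\Omega\,d_j(Q^{\varphi_n},Q'^{\varphi_n})]$, and $|D_yF|\le\kappa(y):=\mathbb P(\Omega,\,y\in\varphi_n(W_j))$. For $f\ge0$, conditions a) and b) of Definition \ref{conv} give
$$\int f\kappa\,\ud\mu_n\le2\,\E\int_{W_j}f(\varphi_nu)\,m(\ud u)=\frac{2m(W_j)}{v_n}\int f\,\ud\mu_n.$$
So $\kappa\le2m(W_j)/v_n$ outside a null set. Particles in this null set can be discarded from the argument of $F$ without changing its expectations.
\end{proof}

\subsection{Convergence of the sampling procedure}
We denote by $k^n_x$, $\Gamma_n$, $\tau_n$, $\Pi_n$ the objects attached to $K_n$.

\begin{lem}\label{continuity}
For every $\pp$ and $j$, we have $\E\,d_j((Q^\pp_{K_n})^{\varphi_n},Q^\pp_K)\to0$. Moreover, for every $\delta$,
$$\tau_n(\delta)\longrightarrow\tau_\infty(\delta):=\frac1{m(W_1)}\,\E\int_{W_1}\|k_u-k_u^\delta\|^2\,m(\ud u).$$
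\end{lem}

\begin{proof}
It suffices to prove the statements along a subsequence of any given subsequence. So we may assume that the convergences in Definition \ref{conv} hold almost surely for all $j$, and argue for a fixed realization of the charts and of $K$.

\emph{Step 1: a common space.} Let $j_n\to\infty$ so slowly that $\varphi_n$ is injective on $W_{j_n}$ and $\int_{W_{j_n}}|J_n-1|\,\ud m\to0$. Glue $E_n$ and $\X$ along $W_{j_n}$ by $\varphi_n$, absorb $g_n$ in $K_n$, and extend both kernels by zero. On the glued part, $\mu_n$ and $m$ differ by $o(1)$ in total variation. Hence $\Pi_n$ and $\Pi$ can be coupled so that they agree there with probability tending to one. We compute norms with the maximum of the two measures. As the kernels are bounded, this only introduces $o(1)$ errors below.

\emph{Step 2: the kernels.} We claim that for every $j$,
\begin{equation}\label{strong}
\int_{W_j}\|k_u^n-k_u\|^2\,m(\ud u)\longrightarrow0.
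\end{equation}
By condition c), the part of the norm coming from any fixed $W_{j'}$ tends to zero. Also, $\|k_u^n\|^2=K_n(u,u)+o(1)$ converges in $L^1(W_j)$ to $\|k_u\|^2$. So the mass of $k_u^n$ outside $W_{j'}$ converges to that of $k_u$, which is small for $j'$ large. This proves \eqref{strong}.

The map $z\mapsto z(1-\delta/|z|)_+$ is $1$-Lipschitz, so \eqref{strong} also holds for the truncated vectors. By condition a), $\tau_n(\delta)$ is the mean over the chart and over $u\in W_1$ of $\|k^n_{\varphi_nu}-k^{n,\delta}_{\varphi_nu}\|^2\le M$. The second statement of the lemma follows.

The truncated vectors have supports of measure at most $M/\delta^2+o(1)$. Hence $\|k_u^{n,\delta}-k_u^\delta\|_{L^1}$ is bounded, and tends to zero in measure on each $W_j$. Moreover,
$$\|\Gamma_n(u,\cdot)-\Gamma(u,\cdot)\|_{L^1}\le\frac M\delta\|k_u^{n,\delta}-k_u^\delta\|_{L^1}+\int|K^\delta(u,z)|\,\|k_z^{n,\delta}-k_z^\delta\|_{L^1}\,m(\ud z)+o(1).$$
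By dominated convergence, the left side tends to zero in $L^1(W_j)$. So does $\Gamma_n(u,u)-\Gamma(u,u)$. By the Mecke formula, and after a further extraction, we almost surely have
\begin{equation}\label{ellone}
\sum_{y\in\Pi_n\cup\Pi}|\Gamma_n(x,y)-\Gamma(x,y)|\longrightarrow0\qquad\text{for every }x\in\Pi,
\end{equation}
and $\Pi_n=\Pi$ on $W_{j_n}$ for $n$ large.

\emph{Step 3: the decisions.} We prove by induction on $i$ that each proposal of $\Pi$ made before time $ih$ receives the same decision in both procedures for $n$ large. Suppose that this holds for $i$, and let $Y^n$ and $Y$ be the two configurations at time $ih$. By \eqref{ellone}, for each $x\in\Pi$, the difference between the vectors $(\Gamma_n(x,y)1_{y\in Y^n})_y$ and $(\Gamma(x,y)1_{y\in Y})_y$ tends to zero in $\ell^1$. In particular, $\chi_y$ converges for every $y\in Y$.

The sum of order $l$ in \eqref{atilde} equals $\sum_{y\in Y}\Gamma(x,y)b_l(y)$, where
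$$b_1(y)=\chi_y\Gamma(y,x),\qquad b_{l+1}(y)=\chi_y\sum_{y'\in Y}\Gamma(y,y')b_l(y').$$
In both procedures $|b_l|\le MD^{l-1}$. By induction on $l$, the quantity $b_l(y)$ converges for every $y\in Y$. Hence $\tilde\lambda_n(x|Y^n)\to\tilde\lambda(x|Y)$. For a proposal made in $(ih,(i+1)h]$, the mark $r$ is independent of $Y$, so it almost surely differs from $\tilde\lambda(x|Y)$. This completes the induction.

As $\Pi$ has finitely many points in $W_j$, the two outputs agree on $W_j$ for $n$ large.
\end{proof}

\subsection{Conclusion}
By dominated convergence, $\tau_\infty(\delta)\to0$ as $\delta\to0$. Let $i\ge1$. In Proposition \ref{approx}, we choose successively $s$, $T$, $h$, $\delta$, $D$ and $p$, the last one by the Weierstrass theorem. We get parameters $\pp_i$, depending only on $i,\beta,M$ and $\tau_\infty$, such that
$$\limsup_{n\to\infty}v_n^{-1}\,\W(P_{n,\beta},Q^{\pp_i}_{K_n})\le2^{-i}.$$
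By Lemmas \ref{tv} and \ref{continuity},
\begin{equation}\label{cauchy}
\limsup_{n\to\infty}\E\,d_j(P_{n,\beta}^{\varphi_n},Q_K^{\pp_i})\le2^{1-i}m(W_j).
\end{equation}
It follows that $\sum_i\E\,d_j(Q_K^{\pp_i},Q_K^{\pp_{i+1}})<\infty$. So, almost surely, $Q_K^{\pp_i}$ converges in total variation on every $W_j$. The limits are consistent and define a law $\mathcal P_{K,\beta}$. Letting $i\to\infty$ in \eqref{cauchy} gives the convergence claimed in the theorem.

If two sequences converge locally to $K$, we take a common bound $M$. The same parameters $\pp_i$ then serve for both, so the limits are equal.\qed

\begin{rmk}
The procedure only uses $K$ and $m$. So in the three examples above, $\mathcal P_{K,\beta}$ is invariant under the isometries which preserve $K$ up to gauge. For the Fermi gas, it is invariant under all isometries of $\R^d$.
\end{rmk}

\section{Case where $\beta\to0$: proof of Theorem \ref{poisson}}

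\subsection{Completeness of a Poisson sample}
The following lemma is a density statement of Landau type. For the Fock space, results of this kind are in \cite{CLP}. In this section, $\Pi$ and $\Pi_n$ denote unmarked Poisson processes.

\begin{lem}\label{complete}
Let $\Pi$ be a Poisson process on $\R^d$ with intensity $t>\rho$. Almost surely, the vectors $k_y$, $y\in\Pi$, span a dense subspace of $V$.
\end{lem}

\begin{proof}
Let $q(u)$ be the squared distance from $k_u$ to this span. Its law does not depend on $u$. Let $U$ be a cube and $\sigma>0$. Adding the points one at a time, we see that
$$\log\det(1+\sigma^2G_{\Pi\cap U})\ge\sum_{y\in\Pi\cap U}\log\big(1+\sigma^2\operatorname{dist}^2(k_y,\operatorname{span}\{k_{y'}\,;y'\in\Pi-y\})\big).$$
By the Mecke formula, the right side has mean $t|U|\,\E\log(1+\sigma^2q(0))$. By concavity of $\log\det$, the left side has mean at most $\sum_i\log(1+\sigma^2t\gamma_i)$, where the $\gamma_i\in[0,1]$ are the eigenvalues of $K1_UK$. We have
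$$\sum_i\gamma_i=\rho|U|,\qquad\sum_i\gamma_i(1-\gamma_i)=\int_U\int_{U^c}|K|^2=o(|U|)$$
as $|U|\to\infty$, because $|K(u,u')|^2$ is an integrable function of $u-u'$. For each $c>0$, there is $C_c$ such that $\log(1+c\gamma)\le\gamma\log(1+c)+C_c\gamma(1-\gamma)$ on $[0,1]$. Hence
$$t\,\E\log(1+\sigma^2q(0))\le\rho\log(1+\sigma^2t).$$
Dividing by $\log\sigma^2$ and letting $\sigma\to\infty$, we get $\mathbb P(q(0)>0)\le\rho/t<1$.

The event that the span is not dense is translation invariant, so it has probability $0$ or $1$. On this event, a nonzero $f\in V$ vanishes on $\Pi$, and $q(u)>0$ whenever $f(u)\ne0$, that is, for almost every $u$. If the event had probability $1$, we would therefore have $\mathbb P(q(0)>0)=1$.
\end{proof}

\subsection{Lower bound on the partition function}
We now write $Z_N(\theta)$ for the partition function attached to $K_n$, and $a_\sigma$ for the function $a$ with parameter $s=\sigma$. By Definition \ref{conv}, $N/v_n\to\rho$.

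\begin{lem}\label{free}
If $\theta_n\to0$, then $\liminf_nv_n^{-1}\log Z_N(\theta_n)\ge\rho-\rho\log\rho$.
\end{lem}

\begin{proof}
Fix $t>\rho$ and let $\Pi_n$ be a Poisson process with intensity $t\mu_n$. Set
$$\varepsilon_\sigma=\limsup_{n\to\infty}\frac1{v_n}\,\E\int a_\sigma(x|\Pi_n)\,\mu_n(\ud x).$$
We first show that $\varepsilon_\sigma\to0$ as $\sigma\to\infty$. We have
$$a_\sigma(x|X)=\min_{c\in\C^X}\Big(\Big\|k_x-\sum_{y\in X}c_yk_y\Big\|^2+\sigma^{-2}\sum_{y\in X}|c_y|^2\Big).$$
This is nonincreasing in $X$, bounded by $M$, and continuous in the entries of $K_{X+x}$. Write $x=\varphi_n(u)$ with $u$ uniform in $W_1$, and keep only the points of $\Pi_n$ in $\varphi_n(W_j)$. Definition \ref{conv} gives
$$\varepsilon_\sigma\le\frac1{|W_1|}\int_{W_1}\E\,a_\sigma(u|\Pi\cap W_j)\,\ud u.$$
As $j,\sigma\to\infty$, the right side decreases to $\E\,q(0)$, which is $0$ by Lemma \ref{complete}.

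Next, fix $c>0$ and $\sigma\ge1$. Let $\theta\le1$ be so small that $s=e^{c/\theta}\ge\sigma$. By Jensen's inequality with respect to $\Pi_n$,
$$\log\Xi\ge(t-t\log t)v_n-ctv_n+\theta\,\E\log\det(1+s^2G_{\Pi_n}).$$
The number of eigenvalues of $G_{\Pi_n}$ on $V_n$ which are smaller than $\sigma^{-2}$ is at most
$$2\Tr\big(K_n(1+\sigma^2G_{\Pi_n})^{-1}K_n\big)=2\int a_\sigma(x|\Pi_n)\,\mu_n(\ud x).$$
Each of the other eigenvalues contributes at least $2\log(s/\sigma)$ to the logarithm of the determinant. With \eqref{xi}, we obtain
$$\liminf_{n\to\infty}\frac{\log Z_N(\theta)}{v_n}\ge t-t\log t-c(t+\rho)+2(\rho-2\varepsilon_\sigma)(c-\theta\log\sigma)-2M^2e^{-c}.$$
By Hadamard's inequality, $\det K_X\le M^N$ for $|X|=N$. So $Z_N(\theta_n)\ge M^{-\theta N}Z_N(\theta)$ as soon as $\theta_n\le\theta$. Letting $\theta\to0$, we get
$$\liminf_{n\to\infty}\frac{\log Z_N(\theta_n)}{v_n}\ge t-t\log t-c(t-\rho)-4c\,\varepsilon_\sigma-2M^2e^{-c}.$$
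It remains to let $\sigma\to\infty$, then $t\downarrow\rho$, then $c\to\infty$.
\end{proof}

\subsection{Conclusion}
Let $\pi_n$ be the law of the Poisson process with intensity $\rho\mu_n$, and let $\theta_n=\beta_n/2$. The density of $P_{n,\beta_n}$ with respect to $\pi_n$ is at most $M^{\theta_nN}e^{\rho v_n}\rho^{-N}/Z_N(\theta_n)$. By Lemma \ref{free}, $H(P_{n,\beta_n}|\pi_n)=o(v_n)$.

Proposition \ref{entropy} applies to $\pi_n$, for which $\Phi_X=0$ and $\log\E e^{|X|}=(e-1)\rho v_n$. Hence $\W(P_{n,\beta_n},\pi_n)=o(v_n)$. By condition b) of Definition \ref{conv}, $\E\,d_j(\pi_n^{\varphi_n},\pi)\to0$. The first statement of the theorem now follows from Lemma \ref{tv}.

For the second one, let $\beta_i\to0$. By Theorem \ref{main}, we can choose $n_i\uparrow\infty$ such that $\E\,d_j(P^{\varphi_{n_i}}_{n_i,\beta_i},\mathcal P_{K,\beta_i})\to0$. We then apply the first statement to this subsequence.\qed

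\section{Appendix: entropy inequalities for point processes}

Let $v=\mu(E)<\infty$, and let $w$ be a positive function on finite configurations with $w(\emptyset)=1$. Put $\lambda(x|X)=w(X+x)/w(X)$, and define $\Phi_X$ as in Lemma \ref{positive}. Let $\nu$ be the probability measure proportional to $w(X)\ud X$.

\begin{propo}\label{entropy}
Suppose that $\lambda\le\Lambda$ and that $\Phi_X$ is positive semidefinite for every $X$.
\begin{itemize}
\item[a)] Let $Q_T$ be the law at time $T$ of the process with birth rate $\lambda(x|X)\mu(\ud x)$ and death rate one, started from $\emptyset$. Then $H(Q_T|\nu)\le\Lambda e^{-T}v$.
\item[b)] If $\log\E_\nu e^{|X|}\le Bv$ with $B\ge1$, then $\W(Q,\nu)\le4B\sqrt{vH(Q|\nu)}$ for every $Q$ such that $H(Q|\nu)\le v$.
\end{itemize}
\end{propo}

The ingredients of the proof are known, and we assemble them for completeness. Step 1 is the Bochner identity of \cite{BCDP,KKO}, which was recently applied to Gibbs uniqueness for pair potentials in \cite{G}. Step 2 is the entropic independence of \cite{AJKPV}. Step 3 is a localization argument in the sense of \cite{CE}. For discrete analogues of the result see \cite{CGM,CW}, and for the Poisson case see \cite{Wu}.

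\begin{proof}
We use the identity $\E\sum_{x\in X}f(x,X-x)=\E\int f(x,X)\lambda(x|X)\mu(\ud x)$, where expectations are under $\nu$. It shows that the process is reversible. Its generator $\mathcal G$ has Dirichlet form
$$\mathcal E(F,F')=\E\int D_xF\,D_xF'\,\lambda(x|X)\,\mu(\ud x).$$
The hypotheses, with another $\Lambda$, are preserved if $w$ is multiplied by $\prod_{x\in X}z(x)$ with $z$ positive and bounded. They are also preserved if $w$ is replaced by $w(Y+\cdot)/w(Y)$.

\emph{Step 1: variance.} Condition $\nu$ on $|X|\le k$, which amounts to setting $\lambda(\cdot|X)=0$ for $|X|\ge k$. The kernels $\Phi_X$ remain positive semidefinite, and $\mathcal G$ becomes a bounded self-adjoint operator. Expanding the square and using the identity above twice, we get
\begin{multline*}
\E(\mathcal GF)^2=\mathcal E(F,F)+\E\iint(D_xD_yF)^2\lambda(x|X)\lambda(y|X+x)\,\ud\mu^{\otimes2}\\
+\E\iint\Phi_X(x,y)\,D_xF\,D_yF\,\ud\mu^{\otimes2}\ \ge\ \mathcal E(F,F).
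\end{multline*}
So the spectrum of $-\mathcal G$ lies in $\{0\}\cup[1,\infty)$. Its kernel consists of the constants, hence $\Var F\le\mathcal E(F,F)$. Taking $F=X(f)$ and letting $k\to\infty$, we obtain
\begin{equation}\label{var}
\Var X(f)\le\E X(f^2)\qquad\text{for all bounded }f.
\end{equation}

\emph{Step 2: intensities.} For $f$ bounded and $0\le t\le 1$, let $z_t=1+t(e^f-1)$. The second derivative of $t\mapsto\log\E\prod_{x\in X}z_t(x)$ is $\Var X(g)-\E X(g^2)$, computed under the measure tilted by $z_t$, with $g=(e^f-1)/z_t$. It is nonpositive by \eqref{var}. Hence
$$\log\E e^{X(f)}\le\int(e^f-1)\rho_\nu\,\ud\mu,$$
where $\rho_\nu$ is the intensity of $\nu$. Let $Q$ be a law whose intensity $\rho_Q$ is such that $f=\log(\rho_Q/\rho_\nu)$ is bounded. With $\Psi(b,a)=b\log(b/a)-b+a$, the variational formula for the entropy gives
\begin{equation}\label{indep}
H(Q|\nu)\ge\int\Psi(\rho_Q,\rho_\nu)\,\ud\mu.
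\end{equation}

\emph{Step 3: thinning.} Let $Q=F\nu$, where $F$ is bounded above and away from zero. Reveal each particle independently with probability $r\in[0,1]$, and let $Y$ be the revealed configuration. Put
$$A_r(Y)=\int(1-r)^{|U|}w(Y+U)\,\ud U,\qquad u_r(x|Y)=\frac{A_r(Y+x)}{A_r(Y)}\le\Lambda.$$
Under $\nu$, the law of $Y$ is $\nu_r(\ud Y)\propto r^{|Y|}A_r(Y)\,\ud Y$. Under $Q$, it is $F_r\nu_r$, where $F_r(Y)=\E[F(X)|Y]$. As $\partial_rA_r(Y)=-\int A_r(Y+x)\mu(\ud x)$, the measure $\nu_r$ evolves by births at rate $u_r$, and $\partial_rF_r=-\int u_rD_xF_r\,\ud\mu$. So the function $h(r)=H(F_r\nu_r|\nu_r)$ satisfies
$$h'(r)=\E_{\nu_r}\int u_r(x|Y)\,\Psi\big(F_r(Y+x),F_r(Y)\big)\,\mu(\ud x).$$

Given $Y$, the law of the hidden particles under $\nu$ satisfies the hypotheses of the proposition and has intensity $(1-r)u_r$. Under $Q$, their intensity is $(1-r)u_rF_r(Y+x)/F_r(Y)$. Apply \eqref{indep} to these conditional laws, and average over $Y$ under $F_r\nu_r$. By the chain rule for the entropy,
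$$h(1)-h(r)\ge(1-r)h'(r).$$
This means that $(h(1)-h(r))/(1-r)$ is nondecreasing. As $h(0)=0$, we get $h(1)\le h'(1)$. Since $\Psi(b,a)\le(b-a)\log(b/a)$, we have proved, with $\Ent F=\E[F\log F]-\E F\log\E F$, that
\begin{equation}\label{mlsi}
\Ent F\le\mathcal E(F,\log F).
\end{equation}

\emph{Step 4: proof of a).} Along the semigroup, the derivative of $\Ent F$ is $-\mathcal E(F,\log F)$. By \eqref{mlsi}, the entropy at time $T$ is at most $e^{-T}$ times its initial value. This extends to the bounded density $F=1_{X=\emptyset}/\nu(\emptyset)$, by considering $(1-\epsilon)F+\epsilon$ and letting $\epsilon\to0$. The initial entropy is $\log\int w\,\ud X\le\Lambda v$.

\emph{Step 5: proof of b).} Let $F$ be bounded with $|D_xF|\le1$, and let $0<t\le1/2$. Writing the Dirichlet form as a sum over the particles of $X$, we get from \eqref{mlsi}
$$\Ent e^{tF}\le t^2e^t\,\E\big[|X|e^{tF}\big]\le t^2e^t\big(\Ent e^{tF}+Bv\,\E e^{tF}\big).$$
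The second inequality is the variational formula for the entropy. As $t^2e^t\le1/2$, we deduce that $\Ent e^{tF}\le4Bvt^2\,\E e^{tF}$. This says that $t^{-1}\log\E e^{tF}$ has derivative at most $4Bv$. So $\log\E e^{t(F-\E F)}\le4Bvt^2$, and therefore
$$\E_QF-\E_\nu F\le\frac{H(Q|\nu)}t+4Bvt.$$
We conclude by taking $t=\frac12\sqrt{H(Q|\nu)/v}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJKPV} N. Anari, V. Jain, F. Koehler, H.T. Pham, T.-D. Vuong \emph{Entropic independence I: modified log-Sobolev inequalities for fractionally log-concave distributions and high-temperature Ising models}, arXiv:2106.04105.

\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant \emph{Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid}, arXiv:1811.01816.

\bibitem{BGP} F. Benaych-Georges, S. P\'ech\'e \emph{Poisson statistics for matrix ensembles at large temperature}, arXiv:1506.03494.

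\bibitem{Be1} R.J. Berman \emph{Determinantal point processes and fermions on complex manifolds: bulk universality}, arXiv:0811.3341.

\bibitem{Be2} R.J. Berman \emph{Determinantal point processes and fermions on complex manifolds: large deviations and bosonization}, arXiv:0812.4224.

\bibitem{Be3} R.J. Berman \emph{Large deviations for Gibbs measures with singular Hamiltonians and emergence of K\"ahler--Einstein metrics}, arXiv:1609.05422.

\bibitem{BSZ} P. Bleher, B. Shiffman, S. Zelditch \emph{Universality and scaling of correlations between zeros on complex manifolds}, Invent. Math. 142 (2000), 351--395.

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, arXiv:math/0505533.

\bibitem{BEY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau \emph{Universality of general $\beta$-ensembles}, Duke Math. J. 163 (2014), 1127--1190.

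\bibitem{BL} J. Boursier, T. Lebl\'e \emph{Existence of a fluid phase for the two-dimensional one-component plasma}, arXiv:2611.17174.

\bibitem{BH} P. Br\"and\'en, J. Huh \emph{Lorentzian polynomials}, Ann. of Math. 192 (2020), 821--891.

\bibitem{CE} Y. Chen, R. Eldan \emph{Localization schemes: a framework for proving mixing bounds for Markov chains}, arXiv:2203.04163.

\bibitem{CW} Z. Chen, S. Wang \emph{High-dimensional ultra-log-concave distributions}, arXiv:2609.23994.

\bibitem{CLP} G. Chistyakov, Yu. Lyubarskii, L. Pastur \emph{On completeness of random exponentials in the Bargmann--Fock space}, J. Math. Phys. 42 (2001).

\bibitem{CGM} M. Cryan, H. Guo, G. Mousa \emph{Modified log-Sobolev inequalities for strongly log-concave distributions}, Ann. Probab. 49 (2021).

\bibitem{DE} I. Dumitriu, A. Edelman \emph{Matrix models for beta ensembles}, J. Math. Phys. 43 (2002), 5830--5847.

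\bibitem{DLP} C. Dworaczek Guera, G. Lambert, L. Peilen \emph{Mesoscopic transition for $\beta$-ensembles at intermediary temperature}, arXiv:2609.25301.

\bibitem{GK} N.L. Garcia, T.G. Kurtz \emph{Spatial birth and death processes as solutions of stochastic equations}, arXiv:math/0605620.

\bibitem{G} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller \emph{Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps}, arXiv:2606.28009.

\bibitem{Ho} L. H\"ormander \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968), 193--218.

\bibitem{KaS} M. Katori, T. Shirai \emph{Local universality of determinantal point processes on Riemannian manifolds}, arXiv:2203.07595.

\bibitem{KiS} R. Killip, M. Stoiciu \emph{Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles}, Duke Math. J. 146 (2009), 361--399.

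\bibitem{KKO} Yu. Kondratiev, T. Kuna, N. Ohlerich \emph{Spectral gap for Glauber type dynamics for a special class of potentials}, Electron. J. Probab. 18 (2013).

\bibitem{La} G. Lambert \emph{Poisson statistics for Gibbs measures at high temperature}, arXiv:1912.10261.

\bibitem{LS} T. Lebl\'e, S. Serfaty \emph{Large deviation principle for empirical fields of log and Riesz gases}, Invent. Math. 210 (2017), 645--757.

\bibitem{LT} R. Lyons, A. Thom \emph{Invariant coupling of determinantal measures on sofic groups}, Ergodic Theory Dynam. Systems 36 (2016).

\bibitem{Na} F. Nakano \emph{Level statistics for one-dimensional Schr\"odinger operators and Gaussian beta ensemble}, J. Stat. Phys. 156 (2014).

\bibitem{NT} F. Nakano, K.D. Trinh \emph{Poisson statistics for beta ensembles on the real line at high temperature}, arXiv:1910.00766.

\bibitem{PPT} D. Padilla-Garza, L. Peilen, E. Thoma \emph{Poisson statistics for Coulomb gases at intermediate temperature regimes}, arXiv:2507.08198.

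\bibitem{VV} B. Valk\'o, B. Vir\'ag \emph{Continuum limits of random matrices and the Brownian carousel}, Invent. Math. 177 (2009), 463--508.

\bibitem{Wu} L. Wu \emph{A new modified logarithmic Sobolev inequality for Poisson point processes and several applications}, Probab. Theory Related Fields 118 (2000), 427--438.

\end{thebibliography}
\end{document}
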